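\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\bf Proof\ \ }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ZG}{\mathbb{Z}_p[[\Gamma]]}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tN}{\widetilde{N}}
\DeclareMathOperator{\End}{End}
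\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title{Dense Compact Subgroups and Twisted Forms of Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent{\bf Abstract.}
Let $\Gamma$ be a finitely generated closed subgroup of $\GL_n(A)$, where $A$ is a complete noetherian local domain with finite residue field, and suppose that its Zariski closure is an adjoint simple group. We show that the closed normal subgroups of $\Gamma$ are governed by the ideals of its trace ring. Apart from a few types in characteristics $2$ and $3$, the group $\Gamma$ contains a congruence subgroup of a twisted form over that ring. This extends a theorem of Pink from local fields to rings of any dimension. As an application, we prove for every prime $p$ that a non-abelian free pro-$p$ group is not linear over any commutative profinite ring.
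\end{small}

\section{Introduction}

Let $A$ be a complete noetherian local domain with finite residue field of characteristic $p$, and let $G\subseteq\GL_n$ be an adjoint absolutely simple group over its fraction field $F$. Let $\Gamma$ be a topologically finitely generated closed subgroup of $\GL_n(A)$ whose Zariski closure is $G$. The {\em trace ring} $\cO$ of $\Gamma$ is the closed ring generated by the coefficients of the characteristic polynomials of the operators $\Ad\gamma$, for $\gamma\in\Gamma$. We call $G$ {\em exceptional} if $F$ has characteristic $2$ and $G$ has type $A_1$, $B_r$, $C_r$ or $F_4$, or if $F$ has characteristic $3$ and $G$ has type $G_2$. No group is exceptional in characteristic $0$, whatever the value of $p$.

There are three main results.
\medskip

(1) Every nontrivial closed normal subgroup of $\Gamma$ contains the commutator subgroup of a congruence subgroup defined by a nonzero ideal of $\cO$ (Theorem \ref{normal}). The prime quotients of $\Gamma$ are obtained by evaluation at prime ideals (Theorem \ref{evaluation}).
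\medskip

(2) If $G$ is not exceptional, then $\Gamma$ lies in a twisted form of $G$ over the fraction field of $\cO$. It contains the image of a full congruence subgroup, over $\cO$, of the simply connected cover of that form (Theorem \ref{open}).
\medskip

(3) For every $p$ and $n$, there is a nontrivial pro-$p$ identity satisfied by all pro-$p$ groups of $n\times n$ matrices over commutative profinite rings. In particular, non-abelian free pro-$p$ groups are not linear over such rings (Theorem \ref{free}).
\medskip

Our starting point is the work of Lau and Pianzola \cite{LP} on twisted forms of current algebras. They showed that the maximal ideals of such a form come from the base ring, and that its finite-dimensional simple modules are evaluation modules, whichever form is chosen. It is natural to ask how far this rigidity extends when neither the form nor the base ring is given, and one has only a Zariski dense subobject. For Lie algebras, the theory of polynomial identities supplies the missing scalars \cite{Ra}. For groups there is no scalar multiplication at all. Statement (1) says that both conclusions nevertheless persist for compact groups, and (2) says that the twisted form can be recovered.

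When $\dim A=1$, statement (2) is a case of Pink's theorem on compact groups over local fields \cite{P2}. In higher dimension, the results known to us concern particular groups or require hypotheses on the residual representation. Pink \cite{P1} treated $\SL_2$ for odd $p$. For the ``big image'' problem for $p$-adic families of Galois representations, see Hida \cite{Hi}, Hida--Tilouine \cite{HT}, Bella\"{\i}che \cite{Be}, and Conti--Lang--Medvedovsky \cite{CLM}. Statement (3) settles a conjecture of Lubotzky and Shalev \cite{LS}. It was proved by Zubkov \cite{Zu} for $n=2$ and odd $p$, by Barnea and Larsen \cite{BL} over local fields, and by Ben-Ezra and Zelmanov \cite{BZ} for $n=2$ over rings of characteristic $2$. Zelmanov \cite{Ze} announced it for $p$ large with respect to $n$. Linear just infinite pro-$p$ groups were studied by Jaikin-Zapirain \cite{JZ}.

Section \ref{two} is devoted to normal subgroups. In \cite{LP}, the density theorem turns an ideal of a form into an ideal of the base ring. Our substitute is Razmyslov's conductor, which shows that the group ring of $\Gamma$ can multiply tangent vectors by all elements of some nonzero ideal. A noetherian argument shows that, deep in the congruence filtration, one can also {\em divide} by a generator of that ideal. Successive approximation, which is also the method of \cite{P2} in dimension one, then gives Theorem \ref{normal}.

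In Section \ref{three}, we reduce modulo the conductor and argue by induction. A closed subring of $A$ can have larger dimension than $A$, so the induction is on the pair $(\dim G,\dim\cO)$. Pink's theorem is used once, to show that congruence subgroups are nontrivial. It is not needed for (1) or (3), and those statements include the exceptional types. We make no claim about (2) in the exceptional types. The applications are in Section \ref{four}.

\bigskip

\noindent{\bf Notation:} The prime $p$ is fixed, and $\Gamma$ always denotes a topologically finitely generated profinite group. A {\em coefficient domain} is a complete noetherian local domain with finite residue field of characteristic $p$. Its normalization in a finite extension of its fraction field is finite over it, and is again a coefficient domain. In characteristic $p$, it is finite over its subring of $p$th powers. The letter $\Omega$ denotes an algebraically closed field. If $B\subseteq\Omega$ is a coefficient domain, a {\em $B$-lattice} is any finitely generated $B$-submodule of an $\Omega$-vector space, with its compact adic topology. Lattices are not required to span.

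\section{Trace rings and normal subgroups}\label{two}

Let $H$ be a linear algebraic group over $\Omega$. A homomorphism $\rho:\Gamma\to H(\Omega)$ is {\em continuous over} a coefficient domain $A\subseteq\Omega$ if, for every regular function $f$ on $H$, the function $f\circ\rho$ is a continuous map into an $A$-lattice. This property passes to closed subgroups of $H$ containing the image, and to homomorphic images of $H$. We call $\rho$ a {\em simple representation} if, in addition, $H$ is adjoint and simple and $\rho(\Gamma)$ is Zariski dense.

In this section and the next, $\Gamma\subseteq G(\Omega)$ is the image of a simple representation, and $\fg=\Lie G$. This includes the groups of the introduction. We regard $G$ as a closed subgroup of $\SL(\fg)$. Every nontrivial normal subgroup of $\Gamma$ is Zariski dense in $G$.

Two coefficient domains in $\Omega$ are {\em commensurable} if they lie in a third which is finite over both. Each lattice over one is then contained in a lattice over the other. In the third ring, each nonzero element of one divides a nonzero element of the other.

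For a nontrivial $G$-module $W$, let $\cO_W$ be the closed ring generated by the coefficients of the characteristic polynomials on $W$ of the elements of $\Gamma$. Let $K_W$ be its fraction field, and let $\Lambda_W\subseteq\End W$ be the $\cO_W$-algebra generated by $\Gamma$.

\begin{lemma}\label{trace}
The ring $\cO_W$ is a coefficient domain, $\Lambda_W$ is finite over it, and $\Gamma\subseteq G(\Omega)$ is continuous over it. All the rings $\cO_W$, for $\Gamma$ and for its open subgroups, are commensurable.
\end{lemma}
\proof The $A$-algebra generated by $\Gamma$ in $\End W$ is finite, so the coefficients in question are integral over $A$. They lie in a finitely generated extension of the fraction field of $A$, hence in a finite one. After enlarging $A$, we may assume that they lie in $A$. The closures are taken there.

Choose finitely many topological generators of $\Gamma$. Let $B$ be the closed subring generated by the coefficients attached to words of length at most $\ell$ in these generators. It is a coefficient domain. By Shirshov's theorem \cite{Ro}, for $\ell$ large the $B$-algebra generated by our generators in $\End W$ is finite over $B$. It is therefore compact, and contains the image of $\Gamma$. The first paragraph now applies to $B$. The ring generated over $B$ by all the coefficients is finite over $B$, hence closed, and equal to $\cO_W$.

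The weights of $W$ span the character group of a maximal torus over $\mathbb{Q}$, and the eigenvalues of $\gamma\in\Gamma$ on $W$ are units integral over $\cO_W$. So its eigenvalues on any other nontrivial module $W'$ are integral over $\cO_W$. Since $\cO_{W'}$ is finite over a closed ring generated by finitely many coefficients, $\cO_W\cO_{W'}$ is finite over $\cO_W$. Taking $W'=\fg$ gives continuity over $\cO_W$. The same argument applies to an open subgroup, since it contains a power of each element.\qed

We write $\cO$, $K$, $\Lambda$ for $\cO_\fg$, $K_\fg$, $\Lambda_\fg$. The {\em congruence subgroups} of $\Gamma$ are the closed normal subgroups
$$\Gamma(c)=\Gamma\cap(1+c\Lambda),\qquad 0\neq c\in\cO.$$
The choice of module and lattice is immaterial, in the following sense.

\begin{lemma}\label{compare}
Let $W$ be a $G$-module, let $B$ be commensurable with $\cO$, and let $P\subseteq\End W$ be a $B$-lattice containing the image of $\Gamma$. For each nonzero $b\in B$, there is a nonzero $c\in\cO$ such that $\Gamma(c)$ maps into $1+bP$.
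\end{lemma}
\proof The entries of $\gamma-1$ on $W$ are polynomials without constant term in its entries on $\fg$. Hence there is an $\cO B$-lattice $P'$ such that $\Gamma(c)$ maps into $1+cP'$ for every $c$. By the Artin--Rees lemma, $P\cap b^mP'\subseteq bP$ for some $m$. Take $c$ divisible by $b^m$ in $\cO B$.\qed

The next lemma is Razmyslov's conductor argument \cite{Ra}, adapted to completed group rings.

\begin{lemma}\label{conductor}
Let $W$ be a nontrivial irreducible $G$-module, and let $R_W$ be the image of $\ZG$ in $\Lambda_W$. Then $K_W\Lambda_W$ is a central simple $K_W$-form of $\End W$. The ring $R_W$ is prime, and each of its nonzero ideals contains $c\Lambda_W$ for some nonzero $c\in\cO_W$.
\end{lemma}
\proof Let $B\subseteq\cO_W$ be the ring $\cO_{\End W}$, where $G$ acts by left multiplication, and let $K_B$ be its fraction field. By Burnside's theorem, $R_W$ spans $\End W$. So $R_W$ is prime, and the finite-dimensional $K_B$-algebra $K_BR_W$ is simple. Its centre $Z$ consists of scalars, and $K_BR_W\otimes_Z\Omega=\End W$. Characteristic polynomials on $W$ are thus reduced characteristic polynomials, so $\cO_W\subseteq Z$. The formula $z=\tr(zx)/\tr(x)$ gives $Z\subseteq K_W$. Hence $K_BR_W=K_W\Lambda_W$ has the stated form.

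Let $f$ be the Capelli polynomial alternating in $D=\dim\End W$ variables $x_i$, with auxiliary variables $y$. Its values on $R_W$ generate a nonzero closed additive subgroup $\fa$, which is an ideal. For $\gamma\in\Gamma$, acting on $\End W$ by left multiplication,
$$f\big((1+t\gamma)x_1,\ldots,(1+t\gamma)x_D;y\big)=\det(1+t\gamma)\,f(x_1,\ldots,x_D;y).$$
Comparing coefficients shows that $\fa$ is a $B$-module. Then $K_B\fa=K_W\Lambda_W$, and $\Lambda_W$ is finite over $B$, so $c\Lambda_W\subseteq\fa\subseteq R_W$ for some $c\neq0$. Any nonzero ideal $\fa'$ of $R_W$ contains the nonzero ideal $(c\Lambda_W)\fa'(c\Lambda_W)$ of $\Lambda_W$, and the latter contains a nonzero scalar.\qed

It follows that the image of $G$ in $\GL(W)$, together with the image of $\Gamma$, descends to the algebraic closure of $K$. The bijective isogeny from $G$ to its image also descends, by the isogeny theorem \cite{Sp}. We can therefore identify $G$ with a split group over the prime field in such a way that
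\begin{equation}\label{finitefield}
\Gamma\subseteq G(K')\quad\hbox{for a finite extension }K'/K.
\end{equation}

The nonzero weights of $\fg$ are the roots, each of multiplicity one. Thus $\fg$ has either one nontrivial composition factor, or two. In the second case $\Omega$ has characteristic $p$, and the nonzero weights of the two factors $W_s$ and $W_l$ are the short and the long roots. We abbreviate the corresponding subscripts to $s$ and $l$. The next lemma accounts for subgroups of Suzuki--Ree type.

\begin{lemma}\label{ree}
Suppose that $\fg$ has two nontrivial composition factors.
\begin{enumerate}
\item[{\rm(1)}] There is a power $q$ of $p$ with $K_s^q\subseteq K_l$ and $K_l^q\subseteq K_s$.
\item[{\rm(2)}] Suppose that $W_s$ and $W_l$ have the same annihilator in $\ZG$. Then there is an automorphism $\sigma$ of $\Omega$ with $\sigma(\cO_s)=\cO_l$ and $\sigma^2(a)=a^p$ for $a\in K_s$. There is also an isogeny $\varphi:G\to G^\sigma$ with $\varphi(\gamma)=\sigma(\gamma)$ for $\gamma\in\Gamma$, such that $W_s$ is the only nontrivial composition factor of $\ker d\varphi$.
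\end{enumerate}
\end{lemma}
\proof Let $\sigma$ be an automorphism of $\Omega$ such that $W^\sigma\simeq W'$ as $\Gamma$-modules, where $W,W'\in\{W_s,W_l\}$. Let $G'\subseteq G\times G^\sigma$ be the closure of the set of pairs $(\gamma,\sigma(\gamma))$. The two modules remain isomorphic over $G'$ and are faithful on points, so both projections of $G'$ are bijective isogenies. On a maximal torus of $G'$, the roots of $G^\sigma$ are thus multiples $q(\alpha)\alpha$ of the roots $\alpha$ of $G$, where $q(\alpha)\in p^{\Z}$ depends only on the length of $\alpha$. As the two root systems have the same type, either $q$ is constant, or the two lengths are interchanged and $q(\hbox{short})=p\,q(\hbox{long})$. Comparing the weights of $W^\sigma$ and $W'$ shows that $q\equiv1$ if $W=W'$. If $W=W_s$ and $W'=W_l$, it shows that $q(\hbox{long})=1$ and $q(\hbox{short})=p$.

(1) If $\sigma$ fixes $K_s$, then $W_s^\sigma\simeq W_s$, so $q\equiv1$ and $\sigma$ fixes the characteristic polynomials on $W_l$. Their coefficients are therefore purely inseparable over $K_s$. They generate $\cO_s\cO_l$ as a finite $\cO_s$-algebra, so $K_l^q\subseteq K_s$ for some $q$. The other inclusion is proved in the same way.

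(2) By Lemma \ref{conductor}, the isomorphism $R_s\simeq R_l$ extends to the central localizations $K_s\Lambda_s\simeq K_l\Lambda_l$. On centres, it gives $\sigma:K_s\to K_l$ carrying the characteristic polynomial of $\gamma$ on $W_s$ to that on $W_l$. This map is continuous on a nonzero ideal of $\cO_s$ contained in $R_s$, so $\sigma(\cO_s)=\cO_l$. The two fields have the same algebraic closure, so $\sigma$ extends to an automorphism of $\Omega$, and $W_s^\sigma\simeq W_l$.

By the first paragraph, $\sigma$ carries the values on $\gamma$ of the short roots to those of the long roots, and those of the long roots to the $p$th powers of those of the short roots. Hence $\sigma^2$ agrees with the Frobenius map on the topological generators of $\cO_s$. Both are local homomorphisms into a coefficient domain, hence continuous, so they agree on $K_s$.

Since $G$ and $G^\sigma$ are adjoint and each $q(\alpha)$ is an integer, the closed subgroup $G'$ projects isomorphically to $G$ on a maximal torus and on each root subgroup. So $G'$ is the graph of an isogeny $\varphi$. Its differential kills the short root spaces and no long root space.\qed

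We embed $\fg$ in $\cE=\End\fg$ as the Lie algebra of $G$, and let $G$ act on $\cE$ by conjugation. Fix a semisimple element $g\in\Gamma$. Let $\eps$ be the projection of $\cE$ onto the image of $\Ad g-1$ along its kernel. Let $\theta$ be the inverse of $\Ad g-1$ on this image, extended by zero. Thus $(\Ad g-1)\theta=\eps$ and $\theta\eps=\theta$.

\begin{proposition}\label{scalars}
Suppose that all congruence subgroups of $\Gamma$ are nontrivial. There exist a coefficient domain $B$ commensurable with $\cO$, a nonzero nonunit $b\in B$, and a $G$-submodule $\fs\subseteq\fg$ with the following properties.
\begin{enumerate}
\item[{\rm(A)}] The image of $\ZG$ in $\End\fs$ contains $bB\eps$ and $bB\theta^2$.
\item[{\rm(B)}] For each $B$-lattice $P\subseteq\cE$, there is a $B$-lattice $P'$ such that, for all $n$ and all $\gamma\in\Gamma$,
$$\gamma-1\in b^nP\quad\Longrightarrow\quad\gamma-1\in\fs+b^{4\lfloor n/3\rfloor}P'.$$
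\end{enumerate}
\end{proposition}
\proof Call the situation of Lemma \ref{ree}(2) the {\em Ree case}. Put $\fs=\ker d\varphi$ in that case, and $\fs=\fg$ otherwise. Let $R$ be the image of $\ZG$ in $\End\fs$.

We first find a normal ring $B$ and a nonzero $b\in B$ such that, for each $a\in B$, some $x_a\in R$ acts as $ab$ on all nontrivial composition factors of $\fs$ and as zero on the trivial ones. If there is only one nontrivial factor $W$, take for $B$ the normalization of $\cO_W$ and apply Lemma \ref{conductor} to the image of the augmentation ideal.

If there are two, their annihilators $\fa_s$ and $\fa_l$ are distinct. Suppose that $\fa_s\subsetneq\fa_l$. The image of $\fa_l$ in $R_s$ then contains $c\Lambda_s$ for some $c\neq0$. By Lemma \ref{compare}, some congruence subgroup acts trivially on $W_l$, and so is trivial. This contradicts our hypothesis, and the reverse inclusion is excluded in the same way. Hence the product of $\fa_l$ with the augmentation ideal has nonzero image in $R_s$, and symmetrically. Let $B$ be the ring of $q$th powers in the normalization of $\cO_s$, with $q$ as in Lemma \ref{ree}(1). Then $B\subseteq K_s\cap K_l$, and Lemma \ref{conductor} provides $x_a$ as a sum of one element from each of these two products.

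In characteristic $0$, the module $\fs$ is irreducible. We put $e=1$, so that $bBe\subseteq R$. In characteristic $p$, choose a power $q\geq\dim\fs$ of $p$. Then $x_1^q=b^qe$, where $e$ is an idempotent acting as $1$ on the nontrivial factors and as $0$ on the trivial ones. The operator $ex_ae-abe$ is nilpotent and commutes with $e$, so
$$(x_1^qx_ax_1^q)^q=b^{2q^2+q}a^qe.$$
After replacing $B$ with $B^q$ and $b$ with $b^{2q^2+q}$, we again have $bBe\subseteq R$.

Let $K_B$ be the fraction field of $B$, and let $\mathfrak J$ be the ideal generated by $e$ in the finite-dimensional algebra $K_BR$. For each $y\in\mathfrak J$, we have $b'By\subseteq R$ for some nonzero $b'\in B$. Put $z=\Ad g-1$ on $\fs$. The operator $(1-e)z$ is nilpotent, so $z^k\in\mathfrak J$ for some $k$. Since $z$ is semisimple, $K_B[z]$ is a product of fields, and the restrictions of $\eps$ and $\theta^2$ to $\fs$ lie in $z^kK_B[z]\subseteq\mathfrak J$. So (A) holds for some nonzero nonunit $b_0$, and for all its nonzero multiples.

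Expanding the equations of $G$ at the identity shows that $\gamma-1\in b^nP$ implies $\gamma-1\in\fg+b^{2n}P'$, for a suitable $P'$. This proves (B) outside the Ree case, with $b=b_0$.

In the Ree case, put $b_1=\sigma(b_0)$, so that $\sigma(b_1)=b_0^p$. By Lemma \ref{ree}(1) and the normality of $B$, there is a power $q$ of $p$ with $b_1^q\in B$. Take $b=(b_0^3b_1^2)^q$. Then $\sigma(b)\in B$, and
$$\sigma(b)^3/b^4=(b_1b_0^{6p-12})^q\in B.$$
If $\gamma-1\in b^nP$, it follows that $\varphi(\gamma)-1=\sigma(\gamma-1)$ is $b^{4\lfloor n/3\rfloor}$ times an element of a fixed lattice. Write $\gamma-1\in X+b^{2n}P'$ with $X\in\fg$. Then $\varphi(\gamma)-1$ and $d\varphi(X)$ differ by $b^{2n}$ times an element of a fixed lattice. So $X$ lies in $\ker d\varphi$ up to an error of the required size.\qed

We now come to the main result of this section.

\begin{theorem}\label{normal}
Let $N$ be a nontrivial closed normal subgroup of $\Gamma$. Then the image of some congruence subgroup $\Gamma(c)$ in $\Gamma/N$ is abelian.
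\end{theorem}
\proof Since $N$ is Zariski dense, it contains a semisimple element $g$ whose centralizer in $G$ is a torus. We may assume that all congruence subgroups are nontrivial, and take $B$, $b$, $\fs$ from Proposition \ref{scalars}. Let $\Lambda_B\subseteq\cE$ be the $B$-algebra generated by $\Gamma$, and put
$$P=\Lambda_B+\eps\Lambda_B,\qquad\Gamma_n=\{\gamma\in\Gamma\ |\ \gamma-1\in b^nP\}.$$
By the Artin--Rees lemma, there is an integer $k$ with $\Gamma_n\subseteq1+b^{n-k}\Lambda_B$ for $n\geq k$.

Call a quantity depending on $n$ {\em negligible} if it lies in $b^{m(n)}P'$, where the lattice $P'$ and the function $m$ are independent of all choices and $m(n)-n\to\infty$. We write $\approx$ for equality up to a negligible term. By Artin--Rees again, a negligible element {\em of $P$} lies in $b^{n+2}P$ once $n$ is large.

Let $J=b^{n-1-k}\Lambda_B$. The map $\gamma\mapsto\gamma-1$ is a continuous $\Gamma$-equivariant homomorphism from $\Gamma\cap(1+J)$ to $J/J^2$, and $J^2$ is negligible. The images of $\Gamma\cap(1+J)$ and $N\cap(1+J)$ are therefore $\ZG$-submodules, and $g-1$ maps the first into the second. For $\gamma\in\Gamma_{n-1}$, property (B) says that $\gamma-1$ lies in $\fs$ up to a negligible term. Using (A), and the identity $\theta^2(\Ad g-1)=\theta$, we obtain two facts.
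\begin{enumerate}
\item[(i)] If $\gamma_i\in\Gamma_{n-1}$ and $a_i\in B$, some $\gamma'\in\Gamma$ satisfies $\gamma'-1\approx\sum_ia_ib\,\eps(\gamma_i-1)$.
\item[(ii)] If $\gamma\in\Gamma_{n-1}$, some $\nu\in N\cap(1+J)$ satisfies $\nu-1\approx b\,\theta(\gamma-1)$.
\end{enumerate}

Let $D_n\subseteq P/bP$ be the set of classes of the elements $b^{-n}\eps(\gamma-1)$, for $\gamma\in\Gamma_n$. Applying (i) to elements of $\Gamma_n$ shows that $D_{n+1}$ contains the $B$-span of $D_n$, for large $n$. As $P/bP$ is noetherian,
\begin{equation}\label{stable}
D_n=D_{n-1}\quad\hbox{for all large }n.
\end{equation}

Now let $y$ be a $\Gamma$-conjugate of $g$ with $Z=yg^{-1}-1\in b^nP$. Let $\mu$ be the minimal polynomial of $g\in\cE$. The differential of $x\mapsto\mu(x)$ at $g$ vanishes on $(\eps\cE)g$. On the centralizer of $g$, it is multiplication by the invertible element $\mu'(g)$. Expanding $\mu(g+Zg)=0$ thus gives $Z\approx\eps Z$. By (\ref{stable}), there is $\gamma\in\Gamma_{n-1}$ with
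$$\eps Z-b\,\eps(\gamma-1)\in b^{n+1}P.$$
Choose $\nu\in N$ for this $\gamma$ as in (ii). Then
$$\nu y\nu^{-1}g^{-1}-1\ \approx\ Z+(1-\Ad g)(\nu-1)\ \approx\ \eps Z-b\,\eps(\gamma-1).$$
Both ends lie in $P$, so $\nu y\nu^{-1}g^{-1}\in\Gamma_{n+1}$ when $n$ is large.

Repeating this step, we find $N$-conjugates of $y$ converging to $g$. Since $N$ is compact, $y$ is $N$-conjugate to $g$. This applies to $y=\delta g\delta^{-1}$ for every $\delta\in\Gamma\cap(1+b^n\Lambda_B)$. Each such $\delta$ thus lies in the product of $N$ with the abelian centralizer of $g$ in $\Gamma$. Lemma \ref{compare} completes the proof.\qed

\section{Evaluation and twisted forms}\label{three}

\subsection{Evaluation representations}

We call an infinite profinite group {\em prime} if $[N_1,N_2]\neq1$ for any two nontrivial closed normal subgroups $N_1,N_2$ of any of its open subgroups. A prime group has no nontrivial solvable normal subgroup. Images of simple representations are prime. So are non-abelian free pro-$p$ groups, since their closed subgroups are free, their nontrivial elements have procyclic centralizers, and they have no nontrivial procyclic normal subgroup \cite{RZ}.

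The {\em complexity} of a simple representation is the pair $(\dim G,\dim\cO)$. We order complexities lexicographically. By Lemma \ref{trace}, the complexity is unchanged on passing to an open subgroup $\Gamma'$. We write $\cO(\Gamma')\subseteq\cO$ for the trace ring of $\Gamma'$.

\begin{lemma}\label{factor}
Let $\rho:\Gamma\to H(\Omega)$ be a homomorphism into a linear algebraic group, continuous over a coefficient domain and with Zariski dense image. Let $N\supseteq\ker\rho$ be a closed normal subgroup with $\Gamma/N$ prime, and let $\Gamma'=\rho^{-1}(H^\circ)$. Then $H^\circ$ has an adjoint simple quotient $G'$ such that the kernel of $\Gamma'\to G'(\Omega)$ is contained in $N$.
\end{lemma}
\proof The subgroup $\Gamma'$ is open. The intersection of the kernels of its maps to the finitely many adjoint simple quotients is solvable modulo $\ker\rho$, so it lies in $N$. By primeness, one of these kernels lies in $N$.\qed

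Let $\fp$ be a nonzero prime of $\cO$. With $K'$ as in (\ref{finitefield}), choose a discrete valuation ring $\cV$ of $K'$ dominating $\cO_\fp$, with residue field $\kappa$. The group $\Gamma$ stabilizes a finitely generated $\cV$-module spanning $\fg(K')$. Take the schematic closure of $G$ in its automorphism group, and apply group smoothening \cite[\S7.1, Theorem 5]{BLR}. We obtain a smooth affine $\cV$-group $\cG$ with generic fibre $G$ and $\Gamma\subseteq\cG(\cV)$. Reduction gives a homomorphism
$$\rho_\fp:\Gamma\longrightarrow\cG(\overline\kappa),$$
which we call {\em evaluation at $\fp$}. It is continuous over $\cO/\fp$. The special fibre $\cG_\kappa$ has dimension $\dim G$, and the characteristic polynomials on $\Lie\cG_\kappa$ are the reductions modulo $\fp$ of those on $\fg$.

\begin{theorem}\label{evaluation}
Let $N$ be a closed normal subgroup of $\Gamma$ with $\Gamma/N$ prime. Suppose that $N\supseteq\Gamma(c)$ for some $c\neq0$, which is automatic if $N\neq1$. By successive evaluations and applications of Lemma \ref{factor}, one obtains an open subgroup $\Gamma'$ and a simple representation $\rho':\Gamma'\to G'(\Omega')$ with the following properties.
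\begin{enumerate}
\item[{\rm(1)}] The kernel of $\rho'$ is $N\cap\Gamma'$.
\item[{\rm(2)}] The complexity of $\rho'$ is strictly less than $(\dim G,\dim\cO)$.
\item[{\rm(3)}] All congruence subgroups of $\rho'(\Gamma')$ are nontrivial.
\item[{\rm(4)}] If $\dim G'=\dim G$, there is a continuous homomorphism from $\cO(\Gamma')$ to the trace ring of $\rho'$ which kills $c\cO\cap\cO(\Gamma')$ and carries the characteristic polynomial of $\Ad\gamma$ to that of $\Ad\rho'(\gamma)$, for all $\gamma\in\Gamma'$.
\end{enumerate}
\end{theorem}
\proof If $N\neq1$, the existence of $c$ follows from Theorem \ref{normal}, since $\Gamma/N$ has no nontrivial abelian normal subgroup. The element $c$ is not a unit, because $N\neq\Gamma$.

Evaluate at the finitely many primes $\fp$ minimal over $c\cO$. Let $\mathfrak n$ be the ideal of those elements of $\Lambda$ which act as zero on all the resulting spaces $\Lie\cG_\kappa$. By Amitsur's formula \cite{Am}, the characteristic polynomial of any $x\in\Lambda$ has coefficients in $\cO$. For $x\in\mathfrak n$, its nonleading coefficients lie in $\bigcap\fp=\sqrt{c\cO}$. So $\mathfrak n$ has nil, and hence nilpotent, image in the noetherian ring $\Lambda/c\Lambda$. It follows that $\bigcap\ker\rho_\fp$ is nilpotent modulo $\Gamma(c)$. By primeness, some $\ker\rho_\fp$ lies in $N$. Lemma \ref{factor} then gives a simple representation $\rho':\Gamma'\to G'(\overline\kappa)$ with $\ker\rho'\subseteq N$.

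We have $\dim G'\leq\dim\cG_\kappa=\dim G$. In the case of equality, $\cG_{\overline\kappa}^{\,\circ}$ is almost simple with adjoint group $G'$. The two Lie algebras have the same weights, so the trace ring of $\rho'$ is the image of $\cO(\Gamma')$ in $\cO/\fp$. It has dimension $\dim\cO/\fp<\dim\cO$. Thus $\rho'$ satisfies (2) and (4).

If (1) or (3) fails, then $\rho'(N\cap\Gamma')$ contains a congruence subgroup of $\rho'(\Gamma')$, and we repeat the construction with this group. Properties (2) and (4) are preserved. The process terminates because the complexity decreases.\qed

\subsection{Recovering the form}

To use congruence subgroups in the other direction, we need to know that they are nontrivial. We detect this over local fields.

\begin{lemma}\label{generic}
Let $C$ be a countable set of nonzero elements of $\cO$. There exist a local field $F_1$ with the same characteristic as $\Omega$, a simple representation $\rho_1:\Gamma\to G(F_1)$, and a continuous homomorphism $\cO\to F_1$ which carries adjoint characteristic polynomials to those of $\rho_1$ and kills no element of $C$. If $\dim\cO>1$, then $\ker\rho_1$ contains a congruence subgroup.
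\end{lemma}
\proof Let $\cO_1$ be the normalization of $\cO$ in $K'$. Then $\Gamma\subseteq G(\cO_1[1/c_1])$ for some $c_1\neq0$, which we take divisible by $p$ in characteristic $0$. Let $f_1,f_2,\ldots$ be a basis of the coordinate ring of $G$ over the prime field. By density, for each $m$ some determinant $\det(f_i(\gamma_j))_{i,j\leq m}$ is nonzero.

In a complete noetherian local ring, an ideal contained in a countable union of primes lies in one of them \cite{SV}. So if $\dim\cO_1>1$, some prime of height one avoids any given countable set of nonzero elements. By induction, there is a prime $\mathfrak r$ with $\dim\cO_1/\mathfrak r=1$ which avoids $C$, $c_1$, and the numerators of our determinants. Let $F_1$ be the fraction field of $\cO_1/\mathfrak r$, and let $\rho_1$ be reduction modulo $\mathfrak r$. The $f_i$ remain linearly independent on its image, which is therefore dense. If $\dim\cO>1$, then $\rho_1$ kills $\Gamma(c)$ for any nonzero $c\in\mathfrak r\cap\cO$.\qed

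We recall Pink's theorem \cite[Theorem 0.2]{P2}. Let $F'$ be a finite product of local fields, let $G'$ be an adjoint absolutely simple group over $F'$, and let $\Delta\subseteq G'(F')$ be compact and Zariski dense in each factor. Then there is a closed subring $E\subseteq F'$, itself a product of local fields over which $F'$ is finite, an adjoint absolutely simple $E$-group $H$, and an isogeny $H_{F'}\to G'$ with nowhere vanishing derivative, such that $\Delta$ lies in the image of $H(E)$. Moreover, the closure of $[\Delta,\Delta]$ is the image of an open subgroup of $\widetilde H(E)$, where $\widetilde H$ is the simply connected cover. In non-exceptional type there are no special isogenies, so $H_{F'}\to G'$ is then an isomorphism.

\begin{proposition}\label{deep}
If $G$ is not exceptional, all congruence subgroups of $\Gamma$ are nontrivial.
\end{proposition}
\proof Suppose that $\Gamma(c)=1$. For each of the countably many open subgroups $\Gamma'$, choose a nonzero $c_{\Gamma'}\in c\cO\cap\cO(\Gamma')$. Apply Lemma \ref{generic} to these elements, and then Theorem \ref{evaluation} to $N=\ker\rho_1$. We obtain an open subgroup $\Gamma'$ and a simple representation $\rho'$ having the same kernel on $\Gamma'$ as $\rho_1$.

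The trace ring of $\rho_1$ has dimension one, so its congruence subgroups are open. By Theorem \ref{normal}, every proper quotient of $\rho_1(\Gamma')\simeq\rho'(\Gamma')$ is virtually abelian. If the trace ring of $\rho'$ had dimension greater than one, Lemma \ref{generic} and Theorem \ref{evaluation}(3) would give a proper quotient which is Zariski dense in a simple group. This is impossible. By (\ref{finitefield}), $\rho'$ therefore takes values in $G'(F_2)$ for a local field $F_2$.

Apply Pink's theorem to the image of $\Gamma'$ in $G(F_1)\times G'(F_2)$. If $E$ were a product of two fields, the two projections would have different kernels. So $E$ is a field. As $G$ is not exceptional, both $G$ and $G'$ are obtained from $H$ by extension of scalars. In particular $\dim G'=\dim G$, and Theorem \ref{evaluation}(4) applies. We now have continuous homomorphisms from $\cO(\Gamma')$ to $F_1$ and to $F_2$. Their product sends the topological generators into $E$, so it takes values in the field $E$. The two homomorphisms thus have the same kernel. But the second kills $c_{\Gamma'}$ and the first does not.\qed

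Assume for the rest of this section that $G$ is not exceptional. Let $\pi:\tG\to G$ be the simply connected cover, with Lie algebra $\tg$, and let $W=d\pi(\tg)$. Then $W$ is irreducible and is the only nontrivial composition factor of $\fg$. It is a faithful module for the Lie algebra $\fg$. Moreover, $\fg$ has no trivial submodule, and $\tg$ has no trivial quotient. See \cite{Hs} or \cite[\S1]{P2}.

It follows that $\cO_W=\cO$ and that $G\to\GL(W)$ is a closed immersion. By Lemma \ref{conductor}, the Zariski closure of $\Gamma$ in the $K$-group of units of $K\Lambda_W$ is a $K$-form $G_K$ of $G$, with $\Gamma\subseteq G_K(K)$. Fix $K$-embeddings of $G_K$ and of its simply connected cover $\tG_K$ in special linear groups. For an ideal $I\subseteq\cO$, let $G(I)$ and $\tG(I)$ be the sets of $K$-points whose matrices are congruent to $1$ modulo $I$, entry by entry. After inverting a nonzero element of $\cO$, both groups extend to twisted forms of Chevalley group schemes.

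\begin{theorem}\label{open}
Suppose that $G$ is not exceptional. Then $\Gamma\subseteq G_K(K)$, and every nontrivial closed normal subgroup $N$ of $\Gamma$ contains $\pi(\tG(I))$ for some nonzero ideal $I\subseteq\cO$. In particular, so does $\Gamma$.
\end{theorem}
\proof Let $\fm$ be the maximal ideal of $\cO$, and let $M$ denote the matrices over $\cO$ of the appropriate size. Put $\tL=\tg_K\cap M$, and let $\tN$ be the closed subgroup $\{x\in\tG(\fm)\ |\ \pi(x)\in N\}$. Call an ideal $I$ {\em attained} if it is generated by the entries of $\gamma-1$, as $\gamma$ runs over some subset of $N$.

We claim that there is a nonzero $b\in\fm$ such that the following hold for all ideals $I\subseteq b^5\cO$.
\begin{enumerate}
\item[(a)] If $x\in\tG(I)$, then $x-1-Y\in b^{-1}I^2M$ for some $Y\in b^{-1}I\tL$.
\item[(b)] If $x\in\tG_K(K)$, $Y\in I\tL$ and $x-1-Y\in b^{-1}I^2M$, then $\pi(x)-1-d\pi(Y)\in b^{-2}I^2M$.
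\item[(c)] There is $Y_0\in\tL$ such that $d\pi(Y_0)$ lies in $M$ and has an entry dividing $b$.
\item[(d)] If $I$ is attained and $Y\in bI\tL$, then $x-1-Y\in b^{-1}I^2M$ for some $x\in\tN$.
\end{enumerate}
The first three hold for all sufficiently divisible $b$, by expanding $\pi$ and the equations of $\tG_K$ at the identity.

For (d), write $\approx$ for congruence modulo $b_0^{-1}I^2M$, where $b_0\neq0$ is independent of $I$ and of the group elements involved. Such uniform estimates are available because the entries of $\Gamma$ have a common denominator. For $\gamma\in N\cap G(I)$, we have $\gamma-1\approx X_\gamma$, where $X_\gamma$ is the image of $\gamma-1$ under a fixed $K$-linear projection onto $\fg_K$. On the closed normal subgroup generated by these elements $\gamma$, the map $x\mapsto x-1$ is additive and $\Gamma$-equivariant up to $\approx$.

The commutator map lifts to a $K$-morphism $G_K\times G_K\to\tG_K$. Let $\delta(g):\fg_K\to\tg_K$ be its differential in the second variable at $(g,1)$, so that $\delta(g)\,d\pi=\Ad g-1$ on $\tg_K$. Choose $c\neq0$ with $c\Lambda_W\subseteq R_W$, and let $g,h\in\Gamma$ and $\lambda\in c\Lambda_W$. Starting from $\gamma$, take the commutator with $h$, then act by an element of $\ZG$ inducing $\lambda$, and finally take the lifted commutator with $g$. This gives $x\in\tN$ with
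$$x-1\approx\delta(g)\,\lambda\,(\Ad h-1)X_\gamma.$$
The maps $\Ad h-1:\fg_K\to W_K$ have no common kernel, the spaces $\delta(g)W_K$ span $\tg_K$, and $K\Lambda_W=\End_KW_K$. So the additive span of the maps $\delta(g)\lambda(\Ad h-1)$ is an $\cO$-module spanning $\Hom_K(\fg_K,\tg_K)$.

Let $I_1$ be the $\cO$-module generated by the coordinates of all the $X_\gamma$ in a fixed basis. By taking products in $\tN$, we realize every element of $b_1I_1\tL$ up to $\approx$, for a fixed $b_1\neq0$. If $I$ is attained, then $b_2I\subseteq I_1+I^2$ for a fixed $b_2\neq0$. When $b_2$ divides $b$, we have $I^2\subseteq b_2\fm I$, and Nakayama's lemma gives $b_2I\subseteq I_1$. This proves (d), provided that $b_0b_1b_2$ divides $b$.

By Proposition \ref{deep}, every congruence subgroup is Zariski dense, so it has nontrivial commutator with $N$. By Lemma \ref{compare}, there is thus a nonzero attained ideal $I_0\subseteq b^5\cO$. Suppose that $I_n\subseteq b^5\cO$ is attained. For $a\in I_n$, apply (d) to $Y=abY_0$, and then (b). We obtain $\gamma_a\in N$ with
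$$\gamma_a-1\in ab\,d\pi(Y_0)+b^3I_nM.$$
Let $I_{n+1}$ be the attained ideal defined by the $\gamma_a$. Then $I_{n+1}\subseteq bI_n$, and (c) gives $b^2I_n\subseteq I_{n+1}+b^3I_n$. By Nakayama's lemma,
$$b^2I_n\subseteq I_{n+1}\subseteq bI_n.$$

Now let $x\in\tG(b^2I_n)$. By (a) and (d), there is $x'\in\tN$ with $x-x'\in b^{-1}I_n^2M$. Since $b^{-1}I_n^2\subseteq b^4I_n\subseteq b^2I_{n+1}$, we get $x\in\tG(b^2I_{n+1})\tN$. Hence $\tG(b^2I_0)\subseteq\tG(b^2I_n)\tN$ for every $n$. The ideals $I_n$ tend to zero and $\tN$ is closed, so $\tG(b^2I_0)\subseteq\tN$.\qed

\section{Applications}\label{four}

\subsection{Free pro-$p$ groups}

\begin{theorem}\label{free}
For every prime $p$ and every $n$, the free pro-$p$ group on two generators contains an element $w\neq1$ with the following property: $w(g,h)=1$ whenever $g$ and $h$ lie in a pro-$p$ subgroup of $\GL_n(A)$, for any commutative profinite ring $A$. In particular, $\GL_n(A)$ has no closed non-abelian free pro-$p$ subgroup.
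\end{theorem}
\proof We first show that no finitely generated non-abelian free pro-$p$ group $\Gamma$ has a faithful simple representation. Otherwise, choose such a group and representation with least complexity. Passing to an open subgroup, we may assume that $\Gamma$ has rank at least $3$. Let $N\neq1$ be the kernel of a surjection onto the free pro-$p$ group of rank $2$. By Theorem \ref{evaluation}, an open subgroup of $\Gamma/N$ has a faithful simple representation of smaller complexity. This subgroup is again finitely generated, free and non-abelian, which is a contradiction.

Let $X$ and $Y$ be generic $n\times n$ matrices, and let $A_0$ be the power series ring over $\Z_p$ in their entries. Consider the representation $x\mapsto1+X$, $y\mapsto1+Y$ of the free pro-$p$ group on $x,y$. By Lemma \ref{factor} and the previous paragraph, its kernel contains an element $w_0\neq1$. Let $q\geq n$ be a power of $p$. Then $w_1=w_0(x^q,y^q)$ is nontrivial, since $x^q$ and $y^q$ freely generate a pro-$p$ group.

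A commutative profinite ring is a product of local ones, so we may assume that $A$ is local. If its residue characteristic is $p$, then $g^q$ and $h^q$ are congruent to $1$ modulo the maximal ideal. They are the images of $1+X$ and $1+Y$ under a continuous homomorphism $A_0\to A$, so $w_1(g,h)=1$. If the residue characteristic is not $p$, a pro-$p$ subgroup embeds in $\GL_n$ of the residue field. It is monomial over the algebraic closure, and hence solvable of derived length bounded in terms of $n$. We take for $w$ any nontrivial element far enough down the derived series of the closed normal subgroup generated by $w_1$.\qed

\subsection{Families of Galois representations}

\begin{corollary}\label{big}
Let $A$ be a coefficient domain, and let $\Delta\subseteq\GL_n(A)$ be a topologically finitely generated closed subgroup. Suppose that its Zariski closure $H$ is connected and reductive, and that the adjoint group $G$ of $H$ is absolutely simple and not exceptional. Let $\cO$ be the trace ring of the image of $\Delta$ in $G$. Then $\Delta$ contains the image in $H$ of $\tG(I)$, for some nonzero ideal $I\subseteq\cO$.
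\end{corollary}
\proof Let $H'$ be the derived group of $H$. Apply Theorem \ref{open} to the image of $\Delta$ in $G$, taking for $N$ the image of $\Delta\cap H'$. We obtain a nonzero proper ideal $I_0$ such that $\tG(I_0)$ maps into the product of $\Delta\cap H'$ with the finite centre of $H'$. The elements of $\tG(I_0)$ which map into $\Delta$ thus form a closed subgroup of finite index. This subgroup is open, so it contains $\tG(\fm^kI_0)$ for some $k$.\qed

Consider a continuous representation into $\GL_n(A)$ of the Galois group of a number field, unramified outside a finite set of places. Its image has an open pro-$p$ subgroup, whose Frattini quotient is finite by the Hermite--Minkowski theorem. The image is therefore topologically finitely generated. So Corollary \ref{big} applies whenever the Zariski closure is as stated. If $A$ has characteristic $0$, it gives a big image theorem for every simple type, every prime $p$, and every Krull dimension, with no hypothesis on the residual representation.

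\end{document}
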